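# Invariant Gibbs dynamics for the two-dimensional Gross–Pitaevskii equation in a harmonic trap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing Wick-ordered nonlinear Schrödinger equation on $\mathbb R^2$ with harmonic potential has a global flow, defined almost everywhere for its Gibbs measure, which preserves that measure. No symmetry is assumed, and every odd power is allowed. The flow is the limit of the Galerkin approximations and the inviscid limit of the stochastic Gross–Pitaevskii equation. It is unique among all random weak solutions whose time marginals are dominated by the Gibbs measure. We also prove that the Gibbs measure is singular with respect to the Gaussian measure, and that it is the only invariant measure when the damping is positive.

## 1. Introduction

### 1.1 Setting

Let $H=-\Delta+|x|^2$ on $\mathbb R^2$. Let $(h_n)$ be the real Hermite basis, with $Hh_n=\lambda_n^2h_n$ and $\lambda_n^2=2(n_1+n_2)+2$, and put $\mathcal H^s=H^{-s/2}L^2$. Fix an integer $m\ge2$ and a coupling $g>0$. For $\gamma\ge0$ and $a=\gamma+i$ we study
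$$du=-a\big(Hu+F(u)\big)dt+\sqrt{2\gamma}\,dW,\qquad F(u)=g:\!|u|^{2m-2}u\!:.\tag{1}$$
Here $W=\sum\beta_nh_n$, with independent complex Brownian motions normalized by $\mathbb E|\beta_n(t)|^2=t$. The main case is $\gamma=0$, the Hamiltonian equation $i\partial_tu=Hu+F(u)$.

Let $\mu$ be the law of $\sum\lambda_n^{-1}\beta_n(1)h_n$. It is carried by $\mathcal H^s$ exactly when $s<-1$. Fix any Borel function $\chi$ with $1_{[0,1/4]}\le\chi\le1_{[0,1]}$, and set
$$S_N=\chi(H/N^2),\qquad \Pi_N=1_{H\le N^2},\qquad \sigma_N(x)=\mathbb E_\mu|S_N\phi(x)|^2.$$
Define the Wick monomials by
$$\sum_{j,k}\frac{\alpha^j\beta^k}{j!\,k!}Q^N_{jk}(\phi)=\exp\big(\alpha S_N\phi+\beta\overline{S_N\phi}-\alpha\beta\sigma_N\big),$$
and put
$$F_N=gQ^N_{m,m-1},\qquad V_N=\frac gm\int Q^N_{mm}\,dx,\qquad \rho_N=\frac{e^{-V_N}\mu}{\mu(e^{-V_N})}.$$
We define $F(\phi)=\lim_lF_{2^l}(\phi)$ in $\mathcal S'$ when this limit exists, and $F(\phi)=0$ otherwise.

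The truncated equation is
$$du_N=-a\big(Hu_N+S_NF_N(u_N)\big)dt+\sqrt{2\gamma}\,dW.\tag{2}$$
It is linear on the high modes. On the low modes it is the sum of a finite-dimensional Hamiltonian flow and the Langevin dynamics of the same energy. Its solutions are global, because $\langle S_NF_N(\phi),\phi\rangle$ is real and bounded below, and it preserves $\rho_N$.

### 1.2 Previous results

On $\mathbb T^2$, Bourgain [B1] constructed the invariant Gibbs flow for the cubic equation. Oh and Thomann [OT] obtained weak solutions for all powers, without uniqueness, and Deng, Nahmod and Yue [DNY] constructed the flow for all powers. Zine [Z] studied the inviscid limit on the torus.

In a trap, invariant Hamiltonian flows were constructed in dimension one by Burq, Thomann and Tzvetkov [BTT] (see also [DR]), and in dimension two for **radial** data by Deng [De]. In those cases the field is a function and the nonlinearity needs no Wick ordering.

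The full two-dimensional problem was studied by de Bouard, Debussche and Fukuizumi [dBDF1] for $m=2$ and $\gamma>0$. Their unknown is $\sqrt2u$, with $g=2$. They constructed an invariant measure as a subsequential limit of $\rho_N$. They proved global existence for large $\gamma$ in the arXiv version, and for all $\gamma>0$ in the published version (see [dBDF2]). In the arXiv version they conjectured that the measure is singular with respect to $\mu$ and is the only invariant measure.

More singular dissipative models in a trap are treated in [DFT, MM]. In particular, [DFT] proves uniqueness of the invariant measure at small coupling for the real three-dimensional model. To my knowledge, no flow has been constructed for $\gamma=0$, even for the cubic equation.

### 1.3 New results

Fix $\epsilon>0$ sufficiently small in terms of $m$. Write $C^\alpha=B^\alpha_{\infty,\infty}(\mathbb R^2)$, and let $\mathcal X$ be the closure of the Schwartz functions in $C^{-\epsilon}$.

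**Theorem 1.** The whole sequence $\rho_N$ converges weakly, on $\mathcal X$ and on $\mathcal H^{-2}$, to a measure $\rho$. Moreover $F_N\to F$ in $L^p(\rho;\mathcal X)$ for all $p<\infty$. Neither limit depends on $\chi$. The measures $\rho$ and $\mu$ are mutually singular.

Call a process $u\in C([0,\infty);\mathcal H^{-2})$ an *admissible solution* if:

- it is adapted to a filtration for which $W$ is a cylindrical Wiener process;
- for every $T$ there is $C_T$ with $\operatorname{Law}(u(t))\le C_T\rho$ for $t\le T$;
- it satisfies the time-integrated form of (1), tested against each $h_n$.

For $\gamma=0$ this is just a random distributional solution with dominated marginals. The condition is analogous to bounded compression in DiPerna–Lions theory. No further regularity or structure is assumed.

**Theorem 2 (main theorem).** Let $m\ge2$, $g>0$ and $\gamma\ge0$.

**(a) Existence.** For $\rho$-almost every $\phi$, almost surely, the solutions of (2) with datum $\phi$ converge in $C([0,\infty);\mathcal H^{-2})$ to a solution $\Phi_t(\phi,W)$ of (1). There is $s_0(m)>0$ such that, for $0<s\le s_0$, all $T$ and all sufficiently large integers $N$,
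$$\sup_{t\le T}\|\Phi_t(\phi,W)-u_N(t)\|_{\mathcal H^{-s}}\le N^{-s/11}.$$

**(b) Uniqueness.** Every admissible solution equals $\Phi(u(0),W)$ almost surely.

**(c) Invariance.** If $\phi$ has law $\rho$ and is independent of $W$, then $\Phi_t(\phi,W)$ has law $\rho$. For each $t_0$, almost surely, $\Phi_{t_0+t}(\phi,W)=\Phi_t\big(\Phi_{t_0}(\phi,W),W_{t_0+\cdot}-W_{t_0}\big)$ for all $t$. For $\gamma=0$, $\Phi$ extends to a group of $\rho$-preserving transformations, modulo null sets.

**(d) Inviscid limit.** For such $\phi$, $\Phi^\gamma(\phi,W)\to\Phi^0(\phi)$ in probability in $C([0,\infty);\mathcal H^{-2})$ as $\gamma\downarrow0$.

**Theorem 3.** Let $\gamma>0$. For every $\phi\in\mathcal X$, equation (1) has a unique global solution in the Da Prato–Debussche sense of Section 7. Its law at time $t$ converges to $\rho$ in total variation as $t\to\infty$. In particular, $\rho$ is the only invariant probability measure on $\mathcal X$.

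Theorems 1 and 3 prove the two conjectures of [dBDF1], for all powers and couplings.

### 1.4 Method

Following an idea of Bourgain and Bulut [BB] (see also [B2, BS]), we obtain a priori bounds from the marginal laws and then estimate the difference of two solutions. The difference equation has a potential of size $(\log N)^B$. A direct Gronwall estimate therefore loses $\exp((\log N)^B)$, which is too much.

The key observation is that the effective size of this potential is only a power of $\log\log N$. A wave of frequency $K$ spends almost all its time where $|x|$ is roughly $K$. There the field has correlation length roughly $1/K$, and the wave does not resolve much finer scales. So few scales of the field contribute, and the wave disperses away from the sparse set where they are large. This is Lemma 6.

The second ingredient, Proposition 5, shows that the nonlinear part of *every* admissible solution gains a full derivative in the scale $\mathcal H^s$.

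**Conventions.** The letter $B$ denotes exponents depending only on $m$. Other constants may also depend on $g,\epsilon,s,T,C_T$. In Sections 2–6 they are uniform for bounded $\gamma\ge0$.

## 2. Linear and Gaussian estimates

Mehler's formula reads
$$e^{-\zeta H}(x,y)=\frac{\exp\big(-\frac14\tanh\zeta\,|x+y|^2-\frac14\coth\zeta\,|x-y|^2\big)}{2\pi\sinh2\zeta}.\tag{3}$$
For $\operatorname{Re}\zeta\ge0$ and $|\operatorname{Im}\zeta|\le1$, this kernel is bounded by $|\sinh2\zeta|^{-1}\lesssim|\zeta|^{-1}$. Since $S_L^2\le\Pi_L\le e^{1-H/L^2}$,
$$\sigma_L(x)\le\sum_{\lambda_n\le L}\lambda_n^{-2}h_n(x)^2\le e\int_{L^{-2}}^\infty e^{-rH}(x,x)\,dr\lesssim\log\big(2+L/\langle x\rangle\big).\tag{4}$$
Operator monotonicity gives, for $0\le s\le1$ and $R\ge1$,
$$\|(1+H/R^2)^{-s/2}f\|_2\le\|\langle x/R\rangle^{-s}f\|_2,\qquad \|\langle x\rangle^sf\|_2+\|\langle\nabla\rangle^sf\|_2\lesssim\|f\|_{\mathcal H^s}.\tag{5}$$
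For a time interval $J$ with $|J|\le1$, set
$$\|v\|_{X(J)}=\|v(\min J)\|_2+\|(\partial_t+aH)v\|_{L^1(J;L^2)}.$$
For $v$ defined on $[0,T]$, set
$$[v]=\sup_{t_0<t}(t-t_0)^{-1/2}\|v(t)-e^{-a(t-t_0)H}v(t_0)\|_2.$$

**Lemma 1.** Let $0<s<1/2$ and $R\ge1$. Then
$$\|v\|_{L^\infty(J;L^2)}+\|v\|_{L^4(J\times\mathbb R^2)}\lesssim\|v\|_{X(J)},\tag{6}$$
$$\|\langle x/R\rangle^{-s}v\|_{L^2(J\times\mathbb R^2)}\lesssim\|(1+H/R^2)^{-s/2}v\|_{X(J)}.\tag{7}$$
If $v(0)=0$ and $\Pi_Kv=0$ with $K\ge R$, then
$$\|\langle x/R\rangle^{-s}v\|_{L^2([0,T]\times\mathbb R^2)}\lesssim(R/K)^{s/2}[v].\tag{8}$$

*Proof.* By Duhamel's formula it suffices to prove (6) and (7) for $v=e^{-atH}f$ on $[0,1]$. By (3) and interpolation, $e^{-atH}e^{-\bar at'H}$ maps $L^{4/3}$ to $L^4$ with norm $\lesssim|t-t'|^{-1/2}$. The $TT^*$ argument and the Hardy–Littlewood–Sobolev inequality give (6).

For (7), first let $Hf=\lambda^2f$; we argue as in [CDHLY]. The one-dimensional Hermite functions satisfy $|h_j(x)|\lesssim(1+j)^{-1/4}$ for $x^2\le j$ [Th]. Hence $\int_{-r}^rh_j^2\lesssim r(1+j)^{-1/2}$ for $r\ge1$. Split the expansion of $f$ according to whether $n_1\ge n_2$. Integrate the first part over $|x_1|\le r$, using orthogonality in $x_2$, and treat the second part symmetrically. This gives
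$$\int_{|x|\le r}|f|^2\lesssim\min(1,r/\lambda)\|f\|_2^2.$$
Summing over $r=2^lR$ yields $\|\langle x/R\rangle^{-s}f\|_2\lesssim\langle\lambda/R\rangle^{-s}\|f\|_2$.

In general, decompose $f=\sum f_l$ into eigenspaces. For fixed $x$, $e^{-\zeta H}f(x)$ is a power series in $e^{-2\zeta}$. The radial maximal theorem for the Hardy space of the disc gives $\int_0^1|e^{-atH}f(x)|^2dt\lesssim\sum_l|f_l(x)|^2$, uniformly in $\gamma$. This proves (7).

For (8), divide $[0,T]$ into intervals of length about $\theta=(R/K)^s$. On each, replace $v$ by the linear evolution of its initial value. By (7), the square of the left side of (8) is $\lesssim(\theta+\theta^{-1}(R/K)^{2s})[v]^2$. ∎

For a random variable $X\ge0$ and a number $Y$, both depending on $N\ge3$, write
$$X\prec Y\quad\text{if}\quad\|X\|_{L^p}\le C(p\log N)^BY\ \text{ for all }p\ge1.$$
Frequency parameters $K,L,M$ lie in $[1,N^{100}]$ unless stated otherwise. By hypercontractivity, a Gaussian polynomial of bounded degree with values in a Hilbert space is $\prec$ its $L^2$ norm.

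We use the following **net principle**. A uniform bound $X_\alpha\prec Y$ passes to the maximum over $N^{O(1)}$ indices, as one sees by taking $p\ge\log N$. If $Y\ge N^{-O(1)}$, it therefore passes to the supremum over a finite-dimensional box of size $N^{O(1)}$ on which $\alpha\mapsto X_\alpha$ has Hölder constant $\prec N^{O(1)}$. This covers the suprema over $x\in\mathbb R^2$ below, since $f=\Pi_Lf$ implies $|\nabla f|+\langle x\rangle|f|\lesssim L^3\|f\|_2$.

The generating function gives $|Q^N_{jk}|\lesssim(\sigma_N^{1/2}+|S_N\phi|)^{j+k}$ and
$$Q^N_{jk}(\phi+\theta)=\sum_{j',k'}\binom j{j'}\binom k{k'}Q^N_{j-j',k-k'}(\phi)(S_N\theta)^{j'}(\overline{S_N\theta})^{k'}.\tag{9}$$

**Lemma 2.** Under $\mu$, for $1\le j+k\le2m$, $M\le L$ and $\psi\in L^2$,
$$\|S_L\phi\|_\infty+|V_L|\prec1,\qquad\|\Pi_L\phi\|_2+\|F_L\|_2\prec L,\tag{10}$$
$$|\langle Q^L_{jk}-Q^M_{jk},\psi\rangle|\prec M^{-1}\|\psi\|_2,\tag{11}$$
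$$\|\Pi_K(F_L-F_M)\|_2\prec K^2/M,\qquad\|Q^L_{jk}-Q^M_{jk}\|_{\mathcal X}\prec M^{-\epsilon}.\tag{12}$$
In (11) and (12), the two cutoffs may use different functions $\chi$. If $z$ is the stationary solution of the linear equation with marginal $\mu$, then for $t\le1$,
$$\Big\|\int_0^te^{-a(t-t')H}\Pi_KF_L(z(t'))\,dt'\Big\|_2\prec t^{1/2}.\tag{13}$$

*Proof.* The $L^\infty$ bound follows from (4) and the net principle. The $L^2$ bounds follow from $\sum_{\lambda_n\le L}\lambda_n^{-2}\lesssim L^2$ and $|F_L|\lesssim(\sigma_L+|S_L\phi|^2)^{m-1}|S_L\phi|$.

Put $l=j+k$ and $\chi_n^L=\chi(\lambda_n^2/L^2)$. The second moment in (11) equals
$$j!\,k!\sum_{n_1,\dots,n_l}\Big(\prod_i\chi^L_{n_i}-\prod_i\chi^M_{n_i}\Big)^2\prod_i\lambda_{n_i}^{-2}\,\Big|\int\psi\,h_{n_1}\cdots h_{n_l}\Big|^2.$$
In a nonzero term all $\lambda_{n_i}\le L$, and one of them exceeds $M/2$. Parseval's identity in that index and (4) bound the sum by $CM^{-2}(\log N)^{l-1}\|\psi\|_2^2$. This proves (11).

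Summing over the $O(K^4)$ modes of $\Pi_K$ gives the first bound in (12). For the second, the Euclidean Littlewood–Paley block of $Q^L_{jk}-Q^M_{jk}$ at frequency $K\le M$ has supremum $\prec K/M$, by (11). The other blocks are bounded by $C\|Q^L_{jk}-Q^M_{jk}\|_\infty\prec1$.

For (13), expand in Hermite modes. Distinct Wick monomials in the modes of $z$ are orthogonal, even at different times. The second moment therefore increases if we replace each squared cutoff by $e^{1-rH}$, where $r=\max(K,L)^{-2}$. Wick's theorem bounds it by
$$C\int_0^t\!\!\int_0^t\!\iint|e^{-\zeta H}(x,y)|\,|\mathcal C(x,y)|^{2m-1}dx\,dy\,dt'dt''.$$
Here $\zeta=r+a(t-t')+\bar a(t-t'')$, and $\mathcal C$ is the kernel of $H^{-1}e^{-(r+\gamma|t'-t''|+i(t'-t''))H}$. By (3),
$$|e^{-\zeta H}(x,y)|\lesssim(r+|t'-t''|)^{-1},\qquad\|\mathcal C\|_\infty\lesssim\log N.$$
Also $\|\mathcal C\|_2^2\le\sum\lambda_n^{-4}e^{-2r\lambda_n^2}\lesssim\log N$. The integral is thus $\lesssim t(\log N)^{2m-1}$. The same comparison, with $t'=t''$, gives $\mathbb EV_L^2\lesssim\|\mathcal C\|_{2m}^{2m}\lesssim(\log N)^{2m-1}$. ∎

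Apply (12) to consecutive dyadic scales and sum. This shows that (12), and the resulting bound
$$\|\Pi_KF_L\|_2\prec K,\tag{14}$$
hold uniformly for all $L\le\infty$, where $F_\infty=F$.

## 3. The Gibbs measure

We use the variational method of Barashkov and Gubinelli [BG], with the time parametrization of [OOT]. Put
$$\nu=1-\tfrac1{2m},\qquad\mathcal E(\theta)=1+\|\theta\|_{\mathcal H^\nu}^2+\|\theta\|_{2m}^{2m}.$$

**Lemma 3.** There is $c>0$ such that, for $2\le l\le2m-1$,
$$|\langle f,\theta_1\cdots\theta_l\rangle|\lesssim\|f\|_{\mathcal X}\max_i\mathcal E(\theta_i)^{1-c}.$$
In particular, this multilinear form is bounded on $\mathcal X\times(\mathcal H^\nu)^l$.

*Proof.* Let $E=\max\mathcal E(\theta_i)$. Splitting at $|x|=R=E^{1/8}$ gives $\|\theta_i\|_2^2\lesssim R^2E^{1/m}+R^{-2\nu}E\lesssim E^{7/8}$. Interpolation with $L^{2m}$ gives $\|\prod\theta_i\|_1\lesssim E^{1-2c}$ for some $c=c(m)>0$.

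Next, $\|\theta(\cdot+y)-\theta\|_2\lesssim|y|^\nu\|\theta\|_{\mathcal H^\nu}$ and $\mathcal H^\nu\subset L^2\cap L^{4m}$. Hence $\|\prod\theta_i\|_{B^\nu_{1,\infty}}\lesssim E^m$. For small $\epsilon$, interpolation gives $\|\prod\theta_i\|_{B^\epsilon_{1,1}}\lesssim E^{1-c}$. Conclude by duality. ∎

### 3.1 The variational formula

Let $\Psi_t=\sum\lambda_n^{-1}\beta_n(t)h_n$, with filtration $(\mathcal F_t)$, and put $\Psi=\Psi_1$. For a progressively measurable drift $\dot\theta$, write $\theta=\int_0^1\dot\theta\,dt$ and $\mathcal K(\theta)=\int_0^1\|\dot\theta\|_{\mathcal H^1}^2dt$. The Boué–Dupuis formula [BD, Ü] states that
$$-\log\mu(e^{-f})=\inf_{\mathbb E\mathcal K(\theta)<\infty}\mathbb E\big[f(\Psi+\theta)+\mathcal K(\theta)\big]$$
whenever $f$ is a Borel function of finitely many modes, bounded below and of polynomial growth.

Define
$$G_N=S_NF_N(\Psi),\qquad\dot Y_N(t)=H^{-1}\mathbb E[G_N\mid\mathcal F_t],\qquad c_N=\mathbb E\mathcal K(Y_N).$$
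By (12) and (14), $G_N$ converges in every $L^p(\mathbb P;\mathcal H^{\nu-2})$. So $Y_N$ converges in every $L^p(\mathbb P;\mathcal H^\nu)$. By (14), for $K\ge3$,
$$\sup_L\mathbb E\mathcal K(\Pi_KY_L)\lesssim(\log K)^B.\tag{15}$$
By (9), $V_N(\Psi+\theta)=V_N(\Psi)+2\operatorname{Re}\langle G_N,\theta\rangle+R_N(S_N\theta)$, where
$$R_N(\theta)=\frac gm\sum_{j+k\ge2}\binom mj\binom mk\int Q^N_{m-j,m-k}(\Psi)\,\theta^j\bar\theta^k.$$
Substitute $\dot\theta=\dot\eta-\dot Y_N$ and complete the square. For bounded $f$ depending on finitely many modes, we get
$$A_N(f):=c_N-\log\mu(e^{-f-V_N})=\inf_\eta\mathbb E\big[f(\Psi-Y_N+\eta)+R_N(\theta_N)+\mathcal K(\eta)\big],$$
where $\theta_N=S_N(\eta-Y_N)$.

By Lemma 3 and (12), $R_N(\theta)\ge\frac gm\|\theta\|_{2m}^{2m}-X_N\mathcal E(\theta)^{1-c}$, where all moments of $X_N$ are bounded uniformly in $N$. Also $\|\theta_N\|^2_{\mathcal H^\nu}\le2\mathcal K(\eta)+2\|Y_N\|_{\mathcal H^\nu}^2$. Young's inequality gives
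$$\mathbb E\big[R_N(\theta_N)+\tfrac12\mathcal K(\eta)\big]\ge c'\,\mathbb E\mathcal E(\theta_N)-C.\tag{16}$$
Together with the choice $\eta=0$, this shows $|A_N(0)|\le C$. Consequently
$$-\log\rho_L(e^{-f})\ge\inf_\eta\mathbb E\big[f(\Psi-Y_L+\eta)+\tfrac12\mathcal K(\eta)\big]-C.\tag{17}$$

Suppose $f$ depends only on $\Pi_K\phi$. For $\theta=\Pi_K(\eta-Y_L)$ we have $\frac12\mathcal K(\eta)\ge\frac14\mathcal K(\theta)-\frac12\mathcal K(\Pi_KY_L)$. Use this and (15) in (17), and apply the variational formula to $4f$. With $\psi=e^{-f}$ we obtain
$$\rho_L(\psi)\le e^{C(\log K)^B}\mu(\psi^4)^{1/4},\quad\text{uniformly in }L.\tag{18}$$
By approximation, (18) holds for every Borel $\psi\ge0$ depending only on $\Pi_K\phi$.

### 3.2 Convergence

Apply (18) to $\psi=X^p$ with $p\ge(\log N)^B$. It follows that (10)–(12) hold uniformly under all the measures $\rho_L$. Summing over dyadic scales, these measures are tight on $\mathcal X$ and on $\mathcal H^{-2}$.

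Let $f$ be a bounded Lipschitz function of $\Pi_K\phi$. Take $N\ge2K$ and $L\ge2N$. Choose $\eta$ within $1/N$ of the infimum defining $A_N(f)$. By (16), $\mathbb E\mathcal E(\theta_N)\le C_f$.

Use $S_N\eta$ as a competitor for $A_L(f)$. This does not increase $\mathcal K$, and it changes the expectation of $f$ by $o(1)$. The argument of $R_L$ becomes $\theta_N+S_NY_N-S_LY_L$. By Lemma 3, and Hölder's inequality for the term of degree $2m$,
$$|R_L(\theta_N+S_NY_N-S_LY_L)-R_N(\theta_N)|\le X_{N,L}\,\mathcal E(\theta_N)^{1-c''}.$$
Here $c''>0$, and $X_{N,L}\to0$ in every $L^p$ as $N\to\infty$, uniformly in $L$.

Thus $A_L(f)\le A_N(f)+o(1)$ uniformly in $L\ge2N$, so $A_N(f)$ converges. Hence $\rho_N(e^{-f})=e^{A_N(0)-A_N(f)}$ converges, and $\rho_N$ has a weak limit $\rho=\rho_\infty$. The comparison allows different functions $\chi$ at levels $N$ and $L$, so $\rho$ does not depend on $\chi$.

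Inequality (18) passes to $\rho$, first for bounded continuous $\psi$ and then by density. The assertions about $F$ in Theorem 1 now follow from (12).

**Lemma 4 (transfer).** Let $X$ be a function of $\Pi_{N^{100}}\phi$ and of an independent noise. If $X\prec Y$ under $\mu$, or under $\rho_N$, then $X\prec Y$ under $\rho_L$, uniformly in $L\le\infty$.

*Proof.* The first case follows from (18) as above, using Jensen's inequality in the noise. For the second, note that $\log\mu(e^{-V_N})\le c_N+C\lesssim(\log N)^B$ and
$$\mu(X>x)\le\mu(e^{-V_N})\,e^y\rho_N(X>x)+\mu(V_N>y).$$
Given $p\ge1$, (10) lets us choose $y=C(p\log N)^B$ so that the last term is at most $e^{-p}$. By Markov's inequality under $\rho_N$, the other term is at most $e^{-p}$ for $x=C'(p\log N)^{B'}Y$. Hence $X\prec Y$ under $\mu$. ∎

### 3.3 Singularity

The Clark–Ocone formula gives $\operatorname{Cov}_\mu(V_N,V_L)=2\mathbb E\operatorname{Re}\langle G_N,Y_L\rangle$. In particular $\operatorname{Var}_\mu V_N=2c_N$. Expanding in orthogonal Wick monomials shows that this covariance is at least $2c_N$ when $L\ge2N$. Since $G_N$ lies in the chaos of order $2m-1$, we also have $\mathbb E\|G_N\|_{\mathcal H^{-1}}^2=2mc_N$.

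Next, $c_N$ is a fixed multiple of $\iint|(S_N^2H^{-1})(x,y)|^{2m}$. Integrating (3) over $|x|^{-2}\le\zeta\le2|x|^{-2}$ shows that $H^{-1}(x,y)\gtrsim1$ on $\{|x|\ge1,\ |x-y|\le1/|x|\}$. This set has infinite measure. Weak lower semicontinuity therefore gives $c_N\to\infty$.

Let $O_N=\{|V_N|<c_N/2\}$, an open set. By Chebyshev's inequality, $\mu(O_N)\to1$. We show that $\rho(O_N)\to0$.

For $L\ge2N$, the variable $\Xi=V_N(\Psi)-2\operatorname{Re}\langle G_N,Y_L\rangle$ has bounded chaos order and mean at most $-2c_N$. Hypercontractivity and the Paley–Zygmund inequality give $\mathbb P(|\Xi|\ge c_N)\ge p_0(m)>0$.

Fix $\lambda>0$. On $\{\mathcal K(\eta)\le\lambda\}$,
$$|V_N(\Psi-Y_L+\eta)-\Xi|\le2\lambda^{1/2}\|G_N\|_{\mathcal H^{-1}}+|R_N(S_N(\eta-Y_L))|.$$
On that event, the right side has expectation $O_\lambda(1+c_N^{1/2})$, uniformly in $\eta$ and $L$. So for large $N$, with probability at least $p_0/2$, either $\mathcal K(\eta)>\lambda$ or $\Psi-Y_L+\eta\notin O_N$.

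Apply (17) with $f=\lambda1_{O_N^c}$ to get $\rho_L(O_N)\le Ce^{-p_0\lambda/4}$. Let $L$, then $N$, then $\lambda$ tend to infinity. This completes the proof of Theorem 1. ∎

## 4. A priori estimates

Fix $T$ and an admissible solution $u$. Let $u_N$ solve (2) with the same datum and noise. Define
$$I_{t_0}f(t)=-a\int_{t_0}^te^{-a(t-t')H}f(t')\,dt',$$
$$w^{t_0}=I_{t_0}F(u),\quad z^{t_0}=u-w^{t_0},\qquad w_N^{t_0}=I_{t_0}S_NF_N(u_N),\quad z_N^{t_0}=u_N-w_N^{t_0}.$$
Thus $z^{t_0}$ and $z_N^{t_0}$ are the linear solutions restarted at time $t_0$.

From now on $N$ is a large integer, frequency parameters are rounded up to integers, and $x\lessapprox y$ means $x\le C(\log N)^By$. Put
$$D=\big\lceil\exp\big((\log\log N)^2\big)\big\rceil.$$
Then $D=N^{o(1)}$, while every positive power of $D$ eventually exceeds every power of $\log N$.

To each dyadic $K\in[2,2N)$ we attach:

- a grid of square *cells* of side $(KD^3)^{-1}$, and the operator $\mathcal A$ that averages over each cell;
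- a coarser grid of square *boxes* of side $D^4/K$, each a union of cells;
- the union $\Omega$ of the cells that meet $\{K/D\le\langle x\rangle\le KD\}$;
- the frequency $M=\min\big(N,D^4\max(K,D^4)\big)$.

By (4), $\sigma_M\lesssim\log D$ on $\Omega$.

### 4.1 The good event

There is an event $\mathcal G_N$ of probability at least $1-CN^{-2}$ on which the following bounds hold.

First, for $0\le t_0\le t\le T$ with $t-t_0\le1$, and for $K,L\le N^{100}$,
$$\|S_Lu(t)\|_\infty+\|S_Lz^{t_0}(t)\|_\infty\lessapprox1,\tag{19}$$
$$\|\Pi_KF(u(t))\|_2\lessapprox K,\qquad\|\Pi_K(F-F_L)(u(t))\|_2\lessapprox K^2/L,\tag{20}$$
$$\|\Pi_KI_{t_0}F_L(z^{t_0})(t)\|_2\lessapprox(t-t_0)^{1/2}.\tag{21}$$
Bounds (19) and (21) also hold for $u_N$ and $z_N^{t_0}$ when $K,L\le N$.

Second, let $\phi$ be $u(t)$ or $u_N(t)$ with $t\le T$. For each dyadic $K<2N$, each $j+k\le2m$ and each box $\mathsf b$,
$$\|\mathcal A(Q^N_{jk}-Q^M_{jk})(\phi)\|_{L^\infty(\Omega)}\le1,\tag{22}$$
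$$\big\|\big(|S_M\phi|-(\log D)^2\big)_+\big\|_{L^2(\mathsf b\cap\Omega)}\lessapprox D/K.\tag{23}$$

*Proof.* Under $\mu$, (11) shows that each cell average in (22) is $\prec D^{-1}$; it vanishes if $M=N$.

The quantity in (23) has $\mu$-expectation $O(1/K)$, because $S_M\phi(x)$ is Gaussian with variance $O(\log D)$ on $\Omega$. It is Lipschitz along the Cameron–Martin space $\mathcal H^1$ with constant $O(D/K)$, because $\langle x\rangle\gtrsim K/D$ on $\Omega$. Gaussian concentration shows that it is $\prec D/K$.

For fixed times, the bounds for $u$ now follow in the sense of $\prec$ from Lemmas 2 and 4. For $z^{t_0}$ we use that $u(t_0)$ is independent of the later noise increments. For (20) we transfer each dyadic increment of $F_L$ separately and sum.

The equation and these fixed-time bounds show that $\Pi_Lu$ is $\frac14$-Hölder in $L^2$, with norm $\prec L^{O(1)}$. The net principle then makes all the bounds uniform in the times and other parameters. In (20) it is again applied to each dyadic increment. In (21), very short intervals are covered by $\|F_L(z^{t_0})\|_2\prec L$.

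For $u_N$, first take $u_N(0)$ with law $\rho_N$. Then $u_N$ is stationary and the same argument applies. The resulting suprema depend only on $(\Pi_Nu_N(0),W)$, so Lemma 4 transfers the bounds to the datum $u(0)$. Finally, apply Markov's inequality with $p=2\log N$. ∎

### 4.2 Regularity of every admissible solution

**Proposition 5.** On $\mathcal G_N$, for $0\le t_0\le t\le T$,
$$\|\Pi_Nw^{t_0}(t)\|_2+\|w_N^{t_0}(t)\|_2\lessapprox(t-t_0)^{1/2}.$$

*Proof.* For $t_0\le t_1\le t$ we have
$$w^{t_0}(t)=e^{-a(t-t_1)H}w^{t_0}(t_1)+w^{t_1}(t),\tag{24}$$
and likewise for $w_N$. It therefore suffices to consider intervals of length $\ell\le(\log N)^{-B'}$, for a large fixed $B'$. By (19),
$$|F_L(u)-F_L(z^{t_0})|\lessapprox|S_Lw^{t_0}|\quad\text{pointwise}.\tag{25}$$
The analogue for $u_N$ and (21) give $\sup\|w_N^{t_0}\|_2\lessapprox\ell^{1/2}+\ell\sup\|w_N^{t_0}\|_2$ on such an interval. This proves the bound for $w_N$.

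*Step 1: a bound on very short intervals.* Let $\omega_K=\sup_{0\le t-t_0\le\ell}\|\Pi_Kw^{t_0}(t)\|_2$. Write
$$F(u)=F_L(z^{t_0})+(F-F_L)(u)+\big(F_L(u)-F_L(z^{t_0})\big).\tag{26}$$
Then (20), (21) and (25) give
$$\omega_K\lessapprox\ell K,\qquad\omega_K\lessapprox\ell^{1/2}+\ell K^2/L+\ell\,\omega_L.$$
Suppose $K\le N^{20}$ and $\ell\le K^{-4/5}$. Pass from frequency $K^2$ to $K^{8/5}$, and then to $K$:
$$\omega_{K^{8/5}}\lessapprox\ell^{1/2}+\ell K^{6/5}+\ell^2K^2\lessapprox\ell^{1/2}+\ell K^{6/5},$$
$$\omega_K\lessapprox\ell^{1/2}+\ell K^{2/5}+\ell^2K^{6/5}\lessapprox\ell^{1/2}.\tag{27}$$

*Step 2: high frequencies.* Let $J=[t_0,t_0+\ell]$, $w=w^{t_0}$ and $\varpi=\langle x/N\rangle^{-9/20}$. Put $L=N^9$ and $L'=N^{18}$.

For $K=2^lL$ with $l\ge1$ and $K\le2L'$, let $P=S_{L'}(\Pi_K-\Pi_{K/2})$. Divide $J$ into $\lceil\ell K^{4/5}\rceil$ equal pieces. By (24) and (27), $Pw$ is a sum of at most $\ell K^{4/5}$ linear waves and a remainder. Each wave starts at a division point with $L^2$ norm $\lessapprox K^{-2/5}$. The remainder is $\lessapprox\ell^{1/2}$ in $L^\infty L^2$. By (7),
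$$\|\varpi Pw\|_{L^2(J\times\mathbb R^2)}\lessapprox\ell K^{2/5}(N/K)^{9/20}+\ell\lessapprox\ell.$$

*Step 3: closing the estimate.* Put $y=\|\varpi S_{L'}w\|_{L^2(J\times\mathbb R^2)}$ and $f=F_{L'}(u)-F_{L'}(z^{t_0})$. By (5) and (25),
$$\|(1+H/N^2)^{-9/40}f\|_{L^1(J;L^2)}\lessapprox\ell^{1/2}y.$$
Use (26) at level $L'$. Since $L^2/L'=1$, it gives $\|\Pi_L(w-I_{t_0}f)\|_{L^\infty L^2}\lessapprox\ell^{1/2}$. Hence (7) and Step 2 yield
$$y\lessapprox\ell+\ell^{1/2}y.$$
For $B'$ large, this implies $y\lessapprox\ell$. Finally,
$$\|\Pi_Nw\|_{L^\infty(J;L^2)}\lessapprox\ell^{1/2}+\ell^{1/2}y\lessapprox\ell^{1/2}.\qquad∎$$

## 5. Stability

Work on $\mathcal G_N\cap\mathcal G_D$. Put $d=\Pi_N(u-u_N)$ and $\xi=S_Nd$. By Proposition 5 and (19),
$$d(0)=0,\qquad[d]+\|d\|_{L^\infty L^2}+\|\xi\|_{L^\infty_{t,x}}\lessapprox1.\tag{28}$$
By (9),
$$F_N(u)-F_N(u_N)=\mathcal U\xi,\qquad\text{where }\ \mathcal Uv=U_1v+U_2\bar v.$$
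Each $U_i$ is a fixed linear combination of terms
$$Q^N_{jk}(u_N)\,\xi^{j'}\bar\xi^{k'},\qquad j+k+j'+k'=2m-2.\tag{29}$$
Choose $B_0=B_0(m)\ge1$ such that $|U_1|+|U_2|\le\Lambda:=(\log N)^{B_0}$. Put $\tau=\Lambda^{-4}$ and $P_K=\Pi_K-\Pi_{K/2}$.

**Lemma 6.** Let $J\subset[0,T]$ have length at most $\tau$, and assume $\|S_{D^8}d(t)\|_\infty\le1$ on $J$. Let $K'\le K<2N$ be dyadic. Suppose $v_1=P_Kv_1$ and $v_2=P_{K'}v_2$ have $X(J)$ norm at most one. Then
$$\Big|\int_J\!\int U_i\,v_1v_2\,dx\,dt\Big|\lesssim\min\big\{\tau(\log D)^B,\ \Lambda(K'/K)^{1/4}\big\}.$$
The same holds if either or both of $v_1,v_2$ are conjugated.

*Proof.* The second bound follows from (7) and (5), which give
$$\|\langle x\rangle^{-1/4}v_1\|_{L^2_{t,x}}\lesssim K^{-1/4},\qquad\|\langle x\rangle^{1/4}v_2\|_{L^2_{t,x}}\lesssim K'^{1/4}.$$
For the first bound, consider one term (29), and use the objects attached to $K$. Any error $\lessapprox D^{-1/8}$ is smaller than $\tau$ and may be discarded.

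*Step 1: restriction to $\Omega$.* On $J\times\{\langle x\rangle<K/D\}$, the $L^2$ norm of $v_1$ is $O(D^{-1/4})$, by (7). On $J\times\{\langle x\rangle>KD\}$ it is $O(D^{-1})$, by (5). So we may restrict the integral to $J\times\Omega$.

*Step 2: averaging over cells.* Poincaré's inequality gives $\|v_i-\mathcal Av_i\|_{L^\infty L^2}\lesssim D^{-3}$. We may therefore replace each $v_i$ by $\mathcal Av_i$.

Next split $\xi$ at frequency $KD^2$. Apply Poincaré's inequality to the low part, and (8) with $R=KD$ and $s=\frac14$ to the high part. By (28),
$$\|\xi-\mathcal A\xi\|_{L^2(J\times\Omega)}\lessapprox D^{-1}+D^{-1/8}.$$
Replacing $\xi$ by $\mathcal A\xi$ in (29) thus causes an error
$$\lessapprox\|\xi-\mathcal A\xi\|_{L^2(J\times\Omega)}\|v_1\|_{L^4_{t,x}}\|v_2\|_{L^4_{t,x}}\lessapprox D^{-1/8},$$
by (6). All factors except $Q^N_{jk}(u_N)$ are now constant on cells, so that factor may also be replaced by its average.

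Put $\Theta=\log D+|S_Mu|+|S_Mu_N|$. On $\Omega$, (22) and $\sigma_M\lesssim\log D$ give
$$|\mathcal AQ^N_{jk}(u_N)|\lesssim\mathcal A(\Theta^{j+k}),\qquad|\mathcal A\xi|\lesssim\mathcal A\Theta.$$
For the second inequality we used $\xi=Q^N_{10}(u)-Q^N_{10}(u_N)$. By Jensen's inequality, it remains to bound
$$\int_J\!\int_\Omega\mathcal A(\Theta^{2m-2})\,|\mathcal Av_1|\,|\mathcal Av_2|.\tag{30}$$

*Step 3: the case $K<D^4$.* Here $M=D^8$. On $\mathcal G_D$, (19) gives $\|S_Mu\|_\infty\lesssim(\log D)^B$. Since $S_Mu_N=S_Mu-S_Md$, the hypothesis gives $\Theta\lesssim(\log D)^B$. This bounds (30) as required.

*Step 4: the case $K\ge D^4$.* Let
$$\Theta_1=\big(|S_Mu|-(\log D)^2\big)_++\big(|S_Mu_N|-(\log D)^2\big)_+.$$
By (19), $\Theta^{2m-2}\lesssim(\log D)^{4m}+(\log N)^B\Theta_1$. The first term contributes $O(\tau(\log D)^{4m})$ to (30).

For the second term, put $\theta=D^4/K^2\le\tau$. Divide $J$ into at most $2\tau/\theta$ intervals $J'$ of length at most $\theta$. We claim that
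$$\sum_{\mathsf b}\|v_i\|^2_{L^4(J'\times\mathsf b)}\lesssim1.\tag{31}$$
Let $\psi_{\mathsf b}$ be a smooth cutoff equal to one on $\mathsf b$ and supported in its double. Apply (6) to $\psi_{\mathsf b}v_i$, using
$$(\partial_t+aH)(\psi_{\mathsf b}v_i)=\psi_{\mathsf b}(\partial_t+aH)v_i-a\big(2\nabla\psi_{\mathsf b}\cdot\nabla v_i+v_i\Delta\psi_{\mathsf b}\big).$$
Take the $\ell^2$ sum over boxes, using Minkowski's inequality and bounded overlap. The initial values and the first term contribute $O(1)$. The commutator contributes $O(\theta K^2D^{-4})=O(1)$. This proves (31).

By (23), (31) and Hölder's inequality,
$$\int_J\!\int_\Omega\mathcal A\Theta_1\,|\mathcal Av_1|\,|\mathcal Av_2|\lessapprox\frac\tau\theta\cdot\theta^{1/2}\frac DK=\frac\tau D.$$
This is negligible even after multiplication by $(\log N)^B$. ∎

**Proposition 7.** Let $0<s\le s_0:=1/(160B_0)$. For large $N$, on $\mathcal G_N\cap\mathcal G_D$,
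$$\sup_{t\le T}\|d(t)\|_{\mathcal H^{-s}}\le N^{-s/10}.$$

*Proof.* Write $d=b+e$, where
$$b=I_0\big(\Pi_NF(u)-S_NF_N(u)\big),\qquad e=I_0S_N\mathcal US_Nd.$$

*The forcing term.* By (28), $[e]\lessapprox1$, and hence $[b]\lessapprox1$. By (20), $\|\Pi_{N^{1/4}}b\|_{L^\infty L^2}\lessapprox N^{-1/2}$. Applying (8) to the remaining frequencies gives
$$\|b\|_{L^\infty\mathcal H^{-s}}+\|\langle x\rangle^{-s}S_Nb\|_{L^2([0,T]\times\mathbb R^2)}\lessapprox N^{-s/8}.$$
By (5), for large $N$,
$$\|b\|_{L^\infty\mathcal H^{-s}}+2|a|\,\|\mathcal US_Nb\|_{L^1([0,T];\mathcal H^{-s})}\le\delta:=N^{-s/9}.\tag{32}$$

*One time step.* Let $T_*\le T$ be maximal such that $\|S_{D^8}d\|_\infty\le1$ on $[0,T_*]$. Put $v=H^{-s/2}e$. Let $J=[t_0,t_1]\subset[0,T_*]$ have length at most $\tau$. By (5), (7) and (32),
$$\|v\|_{X(J)}\le\|v(t_0)\|_2+C\Lambda\tau^{1/2}\|v\|_{X(J)}+\delta.$$
Hence
$$\|v\|_{X(J)}\le2\|v(t_0)\|_2+2\delta.\tag{33}$$
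Since $\gamma\ge0$, the energy identity gives
$$\|v(t_1)\|_2^2\le\|v(t_0)\|_2^2+2|a|\Big|\int_J\langle\mathcal US_NH^{s/2}v,\,S_NH^{-s/2}v\rangle\,dt\Big|+\delta\|v\|_{X(J)}.$$

Decompose both copies of $v$ dyadically, and let $\kappa\ge1$ be the ratio of the two frequencies. The powers of $H$ cost at most $C\kappa^s$. The bound in Lemma 6 is at most
$$C\tau(\log D)^B\min(1,\Lambda^5\kappa^{-1/4})\le C\tau(\log D)^B\Lambda^{40s}\kappa^{-2s}.$$
Also $\sum_K\|P_Kv\|_{X(J)}^2\lesssim\|v\|_{X(J)}^2$, by Minkowski's inequality. Our choices give $\Lambda^{40s}\le(\log N)^{1/4}$ and $(\log D)^B=o((\log N)^{1/4})$. Schur's test therefore bounds the middle term by $\tau(\log N)^{1/2}\|v\|_{X(J)}^2$. With (33), we obtain
$$\|v(t_1)\|_2^2\le\big(1+C\tau(\log N)^{1/2}\big)\|v(t_0)\|_2^2+C\tau^{-1}\delta^2.$$

*Iteration.* Start from $v(0)=0$ and iterate at most $T/\tau+1$ times. This gives
$$\sup_{t\le T_*}\|v(t)\|_2\le C\tau^{-1}e^{C(\log N)^{1/2}}\delta=N^{-s/9+o(1)}.$$
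With (32), this proves the claimed bound on $[0,T_*]$. It also gives
$$\|S_{D^8}d\|_\infty\lesssim D^{24}\|d\|_{\mathcal H^{-s}}=o(1)\quad\text{on }[0,T_*].$$
By continuity, $T_*=T$. ∎

## 6. Proof of Theorem 2

**Approximation of any admissible solution.** We have $u-u_N=d+(1-\Pi_N)w^0$. On $\bigcap_{l\ge1}\mathcal G_{2^lN}$, Proposition 5 gives $\|(1-\Pi_N)w^0\|_{L^\infty\mathcal H^{-s}}\lessapprox N^{-s}$. Together with Proposition 7, this yields
$$\sup_{t\le T}\|u(t)-u_N(t)\|_{\mathcal H^{-s}}\le N^{-s/11}\tag{34}$$
outside an event of probability $O(D^{-2})$. By the Borel–Cantelli lemma, almost surely $\mathcal G_N$ occurs for all large $N$. So almost surely (34) holds for all large $N$.

Define $\Phi(\phi,W)=\lim_Nu_N$ wherever this limit exists. Then $u=\Phi(u(0),W)$ almost surely, which proves (b).

**Existence of an admissible solution.** Let $\tilde u_L$ be the stationary solution of (2) at level $L$, with marginal $\rho_L$. By (10), (14) and the transfer of their dyadic increments, both $\tilde u_L(t)$ and $S_LF_L(\tilde u_L(t))$ have all moments bounded in $\mathcal H^{-3/2}$, uniformly in $L$. The equation gives
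$$\mathbb E\|\tilde u_L(t)-\tilde u_L(t')\|^p_{\mathcal H^{-7/2}}\le C_p|t-t'|^{p/2}\qquad(|t-t'|\le1).$$
Interpolation and Kolmogorov's criterion in $\mathcal H^{-7/4}$ give tightness in $C([0,\infty);\mathcal H^{-2})$.

Let $(u,W)$ be a subsequential limit in law of $(\tilde u_L,W)$. Each $u(t)$ has law $\rho$, and the future increments of $W$ remain independent of the past of $(u,W)$. Test the equation against a fixed $h_n$. Replacing $S_LF_L$, or $F$, by $F_M$ causes an expected error $O_n(M^{-1/2})$, uniformly in large $L$, by (12) and Lemma 4. The map $F_M$ is continuous. Letting $L\to\infty$ and then $M\to\infty$ shows that $u$ solves (1).

Since $(u(0),W)$ has law $\rho\otimes\operatorname{Law}(W)$, applying (34) to this solution proves (a) and the invariance in (c).

**The flow property.** Apply (b) to the admissible solution $u(t_0+\cdot)$. For $\gamma=0$, set $\Phi_{-t}\phi=\overline{\Phi_t\bar\phi}$. The measure $\rho$ is invariant under conjugation, so this gives a solution on $\mathbb R$ with marginals $\rho$. Applying (b) to its time translates and their conjugate time reversals gives the group law.

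**The inviscid limit.** Estimate (34) is uniform for $0\le\gamma\le1$. For fixed $N$, $\Pi_Nu_N$ depends continuously on $\gamma$, by finite-dimensional theory. The remaining part is $(1-\Pi_N)z^0$. It tends to zero in probability in $C([0,T];\mathcal H^{-2})$, uniformly in $\gamma$, because $\sup_t\|\Pi_Kz^0(t)\|_2\prec K$ at every scale. This proves (d). ∎

## 7. Proof of Theorem 3

Fix $\gamma>0$. We use the local theory of Da Prato and Debussche [DPD]. We then combine a strong Feller argument with full support, in the manner of Hairer and Mattingly [HM].

**Local solutions.** For small $t$, formula (3) reads
$$e^{-atH}=\Gamma_t\,e^{\frac12\sinh(2at)\Delta}\,\Gamma_t,\qquad\Gamma_t(x)=e^{-\frac12\tanh(at)|x|^2}.$$
The functions $\Gamma_t$ have uniformly bounded derivatives, and $\|\Gamma_t\|_2\lesssim t^{-1/2}$. The Euclidean heat estimates and the spectral theorem give, for $t\le1$,
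$$\|e^{-atH}f\|_{\mathcal X}+t^{3\epsilon/2}\|e^{-atH}f\|_{C^{2\epsilon}}+t^{(1+\nu+\epsilon)/2}\|e^{-atH}f\|_{\mathcal H^\nu}\lesssim\|f\|_{\mathcal X}.\tag{35}$$
Put $\mathcal Y=C^{2\epsilon}\cap\mathcal H^\nu$. A *solution with datum $\phi$* means $u=z+w$, where $z$ is the linear solution with datum $\phi$, the remainder $w$ is continuous in $\mathcal Y$, and $w=I_0F(u)$.

Let $Z$ be a stationary linear solution driven by $W$. By (12) and the net principle, $Q^{2^l}_{jk}(Z)$ converges almost surely in $C([0,T];\mathcal X)$ to a limit $Q_{jk}(Z)$. By (9) and Lemma 3, simultaneously for all $t$ and all $v\in\mathcal Y$,
$$F(Z(t)+v)=g\sum_{j,k}\binom mj\binom{m-1}kQ_{m-j,m-1-k}(Z(t))\,v^j\bar v^k.$$
Multiplication is bounded from $\mathcal X\times C^{2\epsilon}$ to $\mathcal X$. So this polynomial has $\mathcal X$ norm at most $C(Z)(1+\|v\|_{C^{2\epsilon}})^{2m-1}$, with the corresponding Lipschitz bound.

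Insert $v=e^{-atH}(\phi-Z(0))+w$. For $\epsilon\le1/(12m^2)$,
$$\tfrac12(1+\nu+\epsilon)+\tfrac32\epsilon(2m-1)<1.$$
Hence (35) gives a unique local solution by contraction in $C([0,t_0];\mathcal Y)$. Its existence time is bounded below in terms of $\|\phi\|_{\mathcal X}$ and $C(Z)$.

Send the maximal solution to a cemetery state at its explosion time. By uniqueness, this defines a Markov process, with transition kernels $\mathsf P_t$. The stationary solution of Theorem 2 has $F(u)\in L^p([0,T];\mathcal X)$ for all $p<\infty$. By (35), it is a solution in the present sense. So $\rho$ is invariant for $\mathsf P_t$.

**Continuity in total variation.** Fix $\phi$ and a small $t_0$, and put $\vartheta(t)=\min(1,2-2t/t_0)$. For $\|\phi'-\phi\|_{\mathcal X}\le1$, solve
$$k=e^{-atH}(\phi'-\phi)+I_0\big[\vartheta^{-1}\big(F(u+\vartheta k)-F(u)\big)\big].$$
The bracket is a polynomial in $\vartheta$, so the same contraction argument applies. There is an event $E$, independent of the choice of $\phi'$, with $\mathbb P(E)\to1$ as $t_0\to0$, on which $u$ and $k$ exist on $[0,t_0]$ and
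$$\sup_{t_0/2\le t\le t_0}\|k(t)\|_2\le C(t_0)\|\phi'-\phi\|_{\mathcal X}.$$
On $E$, the process $u+\vartheta k$ solves (1) with datum $\phi'$ and noise $W+(2\gamma)^{-1/2}\int_0^\cdot\vartheta'k\,dt$. It agrees with $u$ at time $t_0$.

Stop this adapted drift if it ceases to exist or if $k$ violates the displayed bound. By Girsanov's theorem and Pinsker's inequality, the law of the noise changes by at most $C'(t_0)\|\phi'-\phi\|_{\mathcal X}$ in total variation. Thus, for $t\ge t_0$,
$$\|\mathsf P_t(\phi,\cdot)-\mathsf P_t(\phi',\cdot)\|_{TV}\le\mathbb P(E^c)+C'(t_0)\|\phi'-\phi\|_{\mathcal X}.$$
Let $\phi'\to\phi$ and then $t_0\to0$. This shows that $\phi\mapsto\mathsf P_t(\phi,\cdot)$ is continuous in total variation for every $t>0$.

**Full support.** Let $h$ be a finite Hermite sum. Then $\rho_N(f(\cdot+h))=\rho_N(fe^{J_N})$, where
$$J_N=V_N(\phi)-V_N(\phi-h)+2\operatorname{Re}\langle\phi,Hh\rangle-\|h\|_{\mathcal H^1}^2.$$
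By (9), (12) and Lemma 4, $\sup_N\rho_N(|J_N|)\le C_h$. For continuous $f$ with $0\le f\le1$, it follows that
$$\rho(f(\cdot+h))\ge e^{-\lambda}\big(\rho(f)-C_h/\lambda\big)\quad\text{for all }\lambda>0.$$
The support of $\rho$ is therefore invariant under a dense set of translations. So it is all of $\mathcal X$.

**Global existence.** If $\rho(A)=0$, invariance shows that the continuous function $\mathsf P_t(\cdot,A)$ vanishes $\rho$-almost everywhere, hence everywhere. Taking $A$ to be the cemetery state proves global existence for every datum. We also obtain $\mathsf P_t(\phi,\cdot)\ll\rho$ for every $\phi$.

**Convergence.** Let $A$ be a tail event of the stationary process. By the Markov property, $\mathbb P(A\mid u(t),\,t\le n)=q_n(u(n))$, where $q_n=\mathsf P_1\tilde q_n$ and $0\le\tilde q_n\le1$. The functions $q_n$ are equicontinuous at every point. By martingale convergence, $\rho(q_n(1-q_n))\to0$.

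A subsequence therefore converges pointwise to a continuous function $q$ with $q(1-q)=0$ on the support of $\rho$. Since $\mathcal X$ is connected, $q$ is constant. Hence $\mathbb P(A)=\rho(q)\in\{0,1\}$, and the tail $\sigma$-field is trivial.

Let $f$ be the density of $\mathsf P_1(\phi,\cdot)$ with respect to $\rho$. Backward martingale convergence for the stationary process gives
$$\|\mathsf P_{1+t}(\phi,\cdot)-\rho\|_{TV}\le\mathbb E\,\big|\mathbb E[f(u(0))\mid u(t'),\,t'\ge t]-1\big|\longrightarrow0.\qquad∎$$
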